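# Stable Semilinear Elliptic Equations: A Pointwise Hessian Estimate and the Universal Rate of Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a stable solution of $-\Delta u=f(u)$ in $B_1\subset\mathbb R^n$, with $f$ nonnegative, nondecreasing, and convex. We prove that at every regular point of $B_{1/2}$ the Laplacian controls the whole Hessian:
$$|D^2u|+\sqrt{f'(u)}\,|\nabla u|\le C(n)\big(f(u)+\|u\|_{L^1(B_1)}\big).$$
The dimension is arbitrary, and $u$ may be singular.

This determines the rate of every unbounded singularity. With $F(t)=\int_t^\infty ds/f(s)$, the function $F(u)$ is $C^{1,1}$ across the singular set and vanishes there exactly to second order. Hence the lower bound $f'(u)\gtrsim|x-x_0|^{-2}$ in a question of Brezis holds if and only if $\liminf f'F>0$. We also obtain Minkowski bounds for the singular set, and the optimal Hausdorff bound $n-10$ whenever $ff''/(f')^2$ stays asymptotically on one side of $1$.

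In the plane we show that stable solutions are always $C^2$, with a universal and sharp logarithmic modulus.

## 1. Introduction

Stable solutions of
$$-\Delta u=f(u)$$
are bounded in dimensions $n\le9$ [3] and can be singular when $n\ge10$. For $e^u$ and $u^p$, singularities are studied through scaling and monotonicity formulas. A general convex $f$ offers neither tool, and even the rate at which $u$ blows up has not been known outside special cases.

We show that this rate is the same for all stable solutions and all their singular points, and that it is given by an explicit formula in $f$. The reason is a pointwise estimate that is uniform in the nonlinearity.

### 1.1. Motivation: singular extremal solutions

Let $f\in C^2$ be positive, nondecreasing, convex, and superlinear, and let $\Omega$ be smooth and bounded. The Gelfand problem
$$-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$
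is solvable up to a parameter $\lambda^\star$, where it has a stable weak solution $u^\star$. Put $\Sigma(u^\star)=\{u^\star=+\infty\}$.

Brezis [1] asked whether $f'(u^\star(x))\simeq|x-x_0|^{-2}$ near an isolated singular point $x_0$. Villegas [12] showed that the lower bound can fail along a sequence. Figalli and Franceschini [6] proved that $r^{2-n}\int_{B_r(x_0)}\lambda^\star f'(u^\star)$ is bounded below along some sequence of radii, and deduced bounds on the dimension of $\Sigma(u^\star)$. Their argument does not locate these radii, which could depend on the point, and it gives no blow-up rate.

### 1.2. First main result: the Laplacian controls the Hessian

We use the class $\mathcal{WS}$ of local weak stable solutions, recalled in Section 2.1.

**Theorem 1.1.** *Let $(u,f)\in\mathcal{WS}(B_1)$. Then*
$$|D^2u|+\sqrt{f'(u)}\,|\nabla u|\le C(n)\big(f(u)+\|u\|_{L^1(B_1)}\big)\qquad\text{in }B_{1/2}\setminus\Sigma(u).$$

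Thus, for stable solutions, the Calderón–Zygmund inequality holds point by point.

Stability is essential. For $n\ge3$, the bubble $u=(\varepsilon/(\varepsilon^2+|x|^2))^{(n-2)/2}$ has Morse index one and bounded $L^1(B_1)$ norm. On $|x|=\sqrt\varepsilon$ it satisfies $f(u)\simeq1$ and $|D^2u|\simeq1/\varepsilon$.

### 1.3. Second main result: the rate of every singularity

**Theorem 1.2.** *Let $x_0\in\Sigma(u^\star)$. Then $F(t)=\int_t^\infty ds/f(s)$ is finite, $F(u^\star)$ is $C^{1,1}$ near $x_0$, and for all small $r$*
$$\frac{\lambda^\star}{2n}\,r^2\le F\Big(\min_{\overline B_r(x_0)}u^\star\Big)\le C(n)\,\lambda^\star r^2 .$$
*Moreover, $f'(u^\star(x))\ge c|x-x_0|^{-2}$ near $x_0$ for some $c>0$ if and only if $\liminf_{t\to\infty}f'(t)F(t)>0$.*

The point $x_0$ need not be isolated, and no asymptotic regularity of $f$ is assumed. In particular, whether the lower bound in Brezis' question holds depends on $f$ alone.

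### 1.4. Third main result: the bound $n-10$

By Theorem 1.2, a tubular neighborhood of the singular set lies in an explicit superlevel set. We can therefore estimate the singular set at whichever levels are most favorable. Let
$$\tau=\frac{ff''}{(f')^2},\qquad\gamma_-=\liminf_{t\to\infty}\tau,\qquad\gamma_+=\limsup_{t\to\infty}\tau .$$

**Theorem 1.3.** *If $\gamma_-\ge1$ or $\gamma_+\le1$, then $\dim_{\mathcal H}\Sigma(u^\star)\le n-10$. This applies to every $f$ that is log-convex, or log-concave, or given for $t\geq 0$ by a power series with nonnegative coefficients.*

The proof is local, and in the local class the bound is attained by $-2\log|x'|$, $x'\in\mathbb R^{10}$.

We do not prove the bound $n-10$ for all $f$. When $\gamma_-<1<\gamma_+$, we obtain it only up to the explicit error in Corollary 2.5, and that case remains open.

### 1.5. The two-dimensional case

In the plane, stable solutions satisfy a universal $C^{1,1}$ estimate [6, Theorem 1.7]. It was expected there that $C^2$ regularity fails without a Dini condition on $f$ [6, Remark 5.8]. In fact it always holds.

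**Theorem 1.4.** *Let $(u,f)\in\mathcal{WS}(B_1)$ with $B_1\subset\mathbb R^2$. Then $u\in C^2(B_1)$ and, with $C$ universal,*
$$|D^2u(x)-D^2u(y)|\le\frac{C\,\|u\|_{L^1(B_1)}}{\log(2/|x-y|)}\qquad\text{for }x,y\in B_{1/2}.$$
*This modulus is optimal.*

## 2. Statement of the results

Throughout, $n\ge2$. Constants $C$ depend only on $n$ unless stated otherwise, while $C'$ may depend on all the data. We write $\langle v\rangle_B$ for the average of $v$ over $B$, and $B_r(E)$ for the $r$-neighborhood of $E$. A negative dimension bound means that the set is empty.

### 2.1. Local weak stable solutions

We follow [3, 6]. Let $f:\mathbb R\to[0,+\infty]$ be lower semicontinuous, nondecreasing, and convex, with left derivative $f'$. Set
$$T_f=\inf\{t:f'(t)=+\infty\}\in(-\infty,+\infty],\qquad f(T_f)=\lim_{t\uparrow T_f}f(t),\qquad F(t)=\int_t^{T_f}\frac{ds}{f(s)}\in[0,+\infty].$$
Then $f$ is finite below $T_f$ and infinite above it.

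We write $(u,f)\in\mathcal{WS}(\Omega)$ if $u\in H^1_{\rm loc}(\Omega)$, both $f(u)$ and $f'(u)$ are locally integrable, $-\Delta u=f(u)$ weakly, and
$$\int f'(u)\xi^2\le\int|\nabla\xi|^2\qquad\text{for all }\xi\in C^1_c(\Omega).$$
This class is preserved by $u\mapsto(u(x_0+r\,\cdot)-a)/b$ with $b>0$, the new nonlinearity being $r^2f(a+b\,\cdot)/b$.

We use the superharmonic representative of $u$ and put $\Sigma(u)=\{u=T_f\}$. All other points are called regular. We need three known facts.

**(F1)** [6, Theorem 2.4] The map $u:\Omega\to(-\infty,T_f]$ is continuous, and $u$ is $C^2$ on the open set $\Omega\setminus\Sigma(u)$.

**(F2)** [3, Theorem 4.1], [6, Theorem 2.6] Let $(u_k,f_k)\in\mathcal{WS}(\Omega)$ with $u_k$ bounded in $L^1_{\rm loc}$. Along a subsequence, $u_k\to u$ in $L^1_{\rm loc}$ and $f_k\to f$ locally uniformly in $(-\infty,\sup u)$, where $(u,f)\in\mathcal{WS}(\Omega)$. By a diagonal argument, the same holds for domains exhausting $\mathbb R^n$.

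**(F3)** [6, Corollary 3.3] There is $M=M(n)$ with the following property. Let $(u,f)\in\mathcal{WS}(\Omega)$, $B=B_r(x)\Subset\Omega$, $a=\langle u\rangle_B$, and $\omega=\langle|u-a|\rangle_B$. If $r^2f'(a+M\omega)<1$, then $|u(x)-a|\le C\omega$.

### 2.2. Pointwise estimates

The following statement contains Theorem 1.1.

**Theorem 2.1.** *Let $(u,f)\in\mathcal{WS}(B_1)$, let $x\in B_{1/2}$ be regular, and put $K=f(u(x))+\|u\|_{L^1(B_1)}$. Then*
$$\langle f(u)\rangle_{B_r(x)}\le CK\qquad\text{for all }r\le\tfrac14,\tag{2.1}$$
$$|D^2u(x)|+\sqrt{f'(u(x))}\,|\nabla u(x)|\le CK,\tag{2.2}$$
$$|\nabla u(x)|\le CK\min\big\{1,\sqrt{F(u(x))}\big\}.\tag{2.3}$$

The central estimate is (2.1). It says that $f(u)+\|u\|_{L^1}$ is locally a Muckenhoupt $A_1$ weight with a dimensional constant.

### 2.3. Behavior near the singular set

In the rest of this section we assume
$$(u,f)\in\mathcal{WS}(\Omega),\qquad\Sigma(u)\ne\emptyset,\qquad\text{and either }T_f=+\infty\text{ or }f(T_f)=+\infty.\tag{2.4}$$
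This covers unbounded solutions as well as nonlinearities of MEMS type.

**Theorem 2.2.** *Assume (2.4). Then $F$ is finite near $T_f$. For each compact $E\subset\Sigma(u)$ there is $r_0>0$ such that, for $x_0\in E$ and $r\le r_0$, we have $F(u)\in C^{1,1}(B_{r_0}(x_0))$ with $|D^2F(u)|\le C$, and*
$$\frac{r^2}{2n}\le\max_{\overline B_r(x_0)}F(u)\le Cr^2,\tag{2.5}$$
$$\frac1C\,f\big(F^{-1}(r^2)\big)\le\min_{\overline B_r(x_0)}f(u)\le\langle f(u)\rangle_{B_r(x_0)}\le C\,f\big(F^{-1}(r^2)\big).\tag{2.6}$$

Brezis' question is governed by the function $\kappa=f'F$, which is unchanged when $f$ is multiplied by a constant.

**Corollary 2.3.** *Assume (2.4) and let $x_0\in\Sigma(u)$. Then*
$$\frac1C\liminf_{t\uparrow T_f}\kappa(t)\le\liminf_{r\downarrow0}\ r^2\min_{\overline B_r(x_0)}f'(u)\le2n\liminf_{t\uparrow T_f}\kappa(t),$$
*and the same holds with $\limsup$ throughout. Moreover $\limsup\kappa\le C$, and $\limsup\kappa\ge1$ if $T_f=+\infty$.*

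When $T_f=+\infty$, we thus have $f'(u)\ge r^{-2}/C$ on the whole ball $B_r(x_0)$ along a sequence of radii. The $\varepsilon$-regularity theorem of [6] gives this for the average over the ball.

### 2.4. The size of the singular set

Suppose also that $f$ is $C^2$ near $T_f$, and define $\gamma_\pm$ as before, with $t\uparrow T_f$. Put
$$J(t)=\int^t\sqrt{f''/f}\,ds,\qquad Q(t)=\frac{\log f'(t)+2\log f(t)+2J(t)}{\log(1/F(t))},$$
where the lower limit of integration is any fixed level close to $T_f$.

**Theorem 2.4.** *Under these assumptions, every nonempty compact $E\subset\Sigma(u)$ satisfies*
$$\overline{\dim}_{\mathcal M}E\le n-2\liminf_{t\uparrow T_f}Q,\qquad\dim_{\mathcal H}E\le\underline{\dim}_{\mathcal M}E\le n-2\limsup_{t\uparrow T_f}Q .$$

**Corollary 2.5.** *Under the same assumptions:*

(i) *If $T_f=+\infty$, set $a=\min\{1,\sqrt{\gamma_-}\}$ and $b=\max\{1,\sqrt{\gamma_+}\}$. Then*
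$$\dim_{\mathcal H}\Sigma(u)\le n-10+4\,\frac{(1-a)(b-1)}{a+b},$$
*where the fraction is read as $1-a$ if $b=+\infty$.*

(ii) *If $T_f<+\infty$ and $\int^{T_f}f=+\infty$, then $\dim_{\mathcal H}\Sigma(u)\le n-4-2\sqrt{\gamma_-}$.*

Part (i) gives Theorem 1.3. Indeed, log-convexity means $\tau\ge1$, and log-concavity means $\tau\le1$. For a power series with nonnegative coefficients, the Cauchy–Schwarz inequality gives $(tf')^2\le f\,(t^2f''+tf')$, that is, $\tau\ge1-f/(tf')$. Hence $\gamma_-\ge1$ unless $f$ is a polynomial, in which case $\gamma_+<1$.

**Example 2.6.** The bound in [6, Theorem 2.18] is $n-2q_f$, where
$$q_f=1+2\liminf\frac{\log f+J}{\log f'}.$$
Take $f=e^\varphi$ with $\varphi$ smooth and convex. Let $\varphi'$ rise from $b_{j-1}$ to $b_j$ on $[j,j+1/b_j]$ and stay constant until $j+1$.

At $t=j+1/b_j$, both $\varphi$ and $J\le C'+\varphi+\int\sqrt{\varphi''}$ are bounded in terms of $j$ and $b_{j-1}$. So $q_f=1$ if $b_j$ grows fast enough. For this $f$ the bound of [6] is $n-2$, whereas ours is $n-10$.

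### 2.5. Comparison with the existing literature

- The closest work is [6]. Besides (F1)–(F3), we use its weighted integral estimate in Theorem 2.4 and its $C^{1,1}$ estimate in Theorem 1.4. The scale in Lemma 3.3 is modelled on the obstacle-type rescaling used there in the plane. If $T_f=+\infty$, Corollary 2.3 gives $\limsup Q\ge q_f$, so Theorem 2.4 recovers the dimension bound of [6] without its two structural hypotheses.
- For radial singular solutions, when $\kappa$ has a limit $q$, the asymptotics $F(u)\sim r^2/(2n-4q)$ are due to Miyamoto [10]. The substitution $F(u)$ is also used by Fujishima and Ioku [8].
- For model nonlinearities, see Wang [13] for the bound $n-10$ with $e^u$, Fu–Wang–Zhang [7] for quantitative stratification with $u^p$, and Dávila–Wang–Wei [5] for optimal regularity with negative powers.
- Regularity was known for $n<6+4\sqrt{\gamma_-}$ by Ye–Zhou [14] and, in the MEMS case, for $n<4+2\sqrt{\gamma_-}$ by Bruera–Cabré [2]. Corollary 2.5 turns both thresholds into codimension bounds.
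- Peng and Zou [11] treat the fractional version of [6], and obtain sharp dimensions for asymptotically exponential or regularly varying $f$.
- Theorem 1.1 resembles the estimate $|A|\le CH$ for mean convex mean curvature flow; see for instance [9].

## 3. The pointwise estimates

We first show that (2.1) implies (2.2) and (2.3). We then prove (2.1) by blow-up, using a Liouville theorem.

### 3.1. Two preliminary lemmas

**Lemma 3.1.** *There is $\eta=\eta(n)>0$ with the following property. If $(v,g)\in\mathcal{WS}(B_1)$, $g'(1)\le1$, and $\|v\|_{L^1(B_1)}\le\eta$, then $|v|\le\frac12$ in $B_{1/2}$ and $|\nabla v(0)|+|D^2v(0)|\le C$.*

*Proof.* For $x\in B_{1/2}$, apply (F3) in $B_{1/4}(x)$. This is allowed because $a+M\omega\le C\eta\le1$. It gives $|v(x)|\le C\eta\le\frac12$.

Testing the equation with a cutoff supported in $B_{1/2}$ yields $g(-\frac12)\le C$. Since $g$ is $1$-Lipschitz on $[-\frac12,\frac12]$, interior $W^{2,p}$ and Schauder estimates conclude the proof. ∎

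**Lemma 3.2.** *Let $v\in L^1(B_1)$ be superharmonic, with $v(0)=0$ and $-\Delta v=\mu\in L^1(B_1)$. Assume that $\langle v_+\rangle_{B_1}\le A$ and that $\langle\mu\rangle_{B_r}\le A$ for all $r\le1$. Then*
$$\langle|v|\rangle_{B_r}\le CAr\qquad\text{for all }r\le1 .$$

*Proof.* The identity $\langle v\rangle_{\partial B_r}=-\frac1n\int_0^rs\langle\mu\rangle_{B_s}\,ds$ gives
$$-Ar^2\le\langle v\rangle_{B_r}\le0.\tag{3.1}$$
Since $|v|=2v_+-v$, we get $\langle|v|\rangle_{B_1}\le3A$. So we may assume $r\le\frac12$.

Write $v=N+h$, where $N$ is the Newtonian potential of $\mu\chi_{B_1}$. Then $\|N\|_{L^1(B_1)}\le CA$, so the harmonic function $h$ satisfies $|\nabla h|\le CA$ in $B_{1/2}$. Summing over dyadic annuli,
$$\langle|\nabla N|\rangle_{B_r}\le C\int_{B_1}\frac{\mu(y)}{(r+|y|)^{n-1}}\,dy\le CA\sum_{j\ge0}2^{-j}.$$
The Poincaré inequality and (3.1) give the claim. ∎

### 3.2. The intrinsic scale

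**Lemma 3.3.** *Let $(u,f)\in\mathcal{WS}(B_1)$ and let $x\in B_{1/2}$ be regular. Suppose that $K>0$ and $A\ge1$ satisfy*
$$f(u(x))+\|u\|_{L^1(B_1)}\le K,\qquad\langle f(u)\rangle_{B_r(x)}\le AK\quad\text{for all }r\le\tfrac14 .$$
*Define*
$$d=\sup\{s:f(u(x)+s)\le2K\}\in(0,+\infty],\qquad\rho=\min\big\{\sqrt{d/K},\tfrac14\big\}.$$
*Then, for constants $\theta\in(0,1)$ and $C_A$ depending only on $n$ and $A$:*

(a) $\langle(u-u(x))_+\rangle_{B_r(x)}\le2Ad$ *for all $r\le\frac14$;*

(b) $f(u)\le2K$ *in $B_{\theta\rho}(x)$;*

(c) $f'(u(x))\le4\rho^{-2}$, $\ |\nabla u(x)|\le C_AK\rho$, *and* $|D^2u(x)|\le C_AK$.

*Proof.* **Step 1: Consequences of convexity.** If $s>s'>d$, then $f(u(x)+s')-f(u(x))\ge K$, and convexity gives $f(u(x)+s)\ge Ks/s'$. Letting $s'\downarrow d$, we obtain
$$(u-u(x))_+\le d\,\big(1+f(u)/K\big).$$
Averaging proves (a).

Next, $0\le f\le2K$ below the level $u(x)+K\rho^2$. By convexity,
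$$f'\big(u(x)+\tfrac12K\rho^2\big)\le4\rho^{-2},\tag{3.2}$$
which contains the first bound in (c).

**Step 2: Smallness below the scale $\rho$.** We claim that
$$\langle(u-u(x))_+\rangle_{B_\rho(x)}\le CAK\rho^2 .$$
If $\rho<\frac14$, this is (a). If $\rho=\frac14$, it follows from $\|u\|_{L^1}\le K$ and $u(x)\ge\langle u\rangle_{B_{1/4}(x)}\ge-CK$.

Lemma 3.2, applied to $(u(x+\rho\,\cdot)-u(x))/(K\rho^2)$, now gives
$$\langle|u-u(x)|\rangle_{B_{\delta\rho}(x)}\le CA\,\delta\,K\rho^2\qquad\text{for }0<\delta\le1.\tag{3.3}$$

**Step 3: Conclusion.** Let
$$v(y)=\frac{2\,\big(u(x+\delta\rho y)-u(x)\big)}{K\rho^2},$$
and let $g$ be its nonlinearity. By (3.2) and (3.3), $g'(1)\le4\delta^2$ and $\|v\|_{L^1(B_1)}\le CA\delta$. So Lemma 3.1 applies when $\delta=\delta(n,A)$ is small.

It gives $u\le u(x)+\frac14K\rho^2$ in $B_{\delta\rho/2}(x)$, which proves (b) with $\theta=\delta/2$. Its derivative bounds give the rest of (c). ∎

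### 3.3. A Liouville theorem

**Proposition 3.4.** *Let $(v,g)\in\mathcal{WS}(\mathbb R^n)$ satisfy $\langle|v|\rangle_{B_R}\le C'R^N$ for some $N$ and all $R\ge1$. If $g(v(x_0))=0$ at some point $x_0$ with $v(x_0)<+\infty$, then $v$ is harmonic.*

*Proof.* Suppose not. Then $t_0=\sup\{t:g(t)=0\}$ is finite, and $v(x_0)\le t_0$. Normalize $x_0=0$ and $t_0=0$. Thus $g=0$ on $(-\infty,0]$ and $g'>0$ on $(0,\infty)$.

**Step 1: Blow-down.** Let $a(R)=\langle v\rangle_{B_R}$ and $\omega(R)=\langle|v-a(R)|\rangle_{B_R}$. Since $v(0)\le0$ and $v$ is superharmonic but not harmonic, there is $c>0$ such that, for large $R$,
$$a(R)\le-c,\qquad\omega(R)>0 .$$
As $R^{-N-1}\omega(R)\to0$, we can choose $R_j$ maximizing this quantity on $[j,\infty)$. Set
$$v_j=\frac{v(R_j\,\cdot)-a(R_j)}{\omega(R_j)},\qquad s_j=\frac{-a(R_j)}{\omega(R_j)}>0 .$$
The nonlinearity $g_j$ of $v_j$ vanishes on $(-\infty,s_j]$. Also,
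$$\langle v_j\rangle_{B_1}=0,\qquad\langle|v_j|\rangle_{B_1}=1,\qquad\langle|v_j|\rangle_{B_\Lambda}\le2\Lambda^{n+N+1}\quad(\Lambda\ge1).\tag{3.4}$$
The last bound follows from $\omega(\Lambda R_j)\le\Lambda^{N+1}\omega(R_j)$ and $|a(\Lambda R)-a(R)|\le\Lambda^n\omega(\Lambda R)$. Pass to a subsequence with $s_j\to s\in[0,+\infty]$.

**Step 2: The case $s=+\infty$.** The functions $v_j/s_j$ tend to zero in $L^1(B_1)$, and their nonlinearities vanish on $(-\infty,1]$. By Lemma 3.1, $v_j\le s_j/2$ in $B_{1/2}$ for large $j$.

This means that $v<0$ in $B_{R_j/2}$. Hence $g(v)\equiv0$, a contradiction.

**Step 3: The case $s<+\infty$.** Now $\omega(R_j)\ge c/s_j\ge c_1>0$. By (3.4) and (F2), a subsequence of $(v_j,g_j)$ converges to some $(v_*,g_*)\in\mathcal{WS}(\mathbb R^n)$.

Fix $\delta>0$. Testing stability with a cutoff gives
$$|\{v>\delta\}\cap B_R|\le\frac{C R^{n-2}}{g'(\delta)} .$$
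Therefore $|\{v_j>s_j+\delta/c_1\}\cap B_\Lambda|\to0$ for every $\Lambda$. Since $\delta$ is arbitrary, $v_*\le s$.

It follows that $g_*=\lim g_j=0$ on $(-\infty,\sup v_*)$. By lower semicontinuity, $g_*$ also vanishes at $\sup v_*$. Thus $v_*$ is harmonic and bounded above, hence constant. This contradicts (3.4). ∎

### 3.4. Proof of Theorem 2.1

We may assume $u\not\equiv0$, so that $K>0$.

**Step 1: Choice of a scale.** Suppose that (2.1) fails. Then there are $(u_k,f_k)\in\mathcal{WS}(B_1)$ and regular points $x_k\in B_{1/2}$ such that
$$M_k:=\sup_{r\le1/4}\langle f_k(u_k)\rangle_{B_r(x_k)}>k\,\big(f_k(u_k(x_k))+\|u_k\|_{L^1(B_1)}\big).$$
By (F1), $M_k$ is finite. Choose $r_k\le\frac14$ with $\langle f_k(u_k)\rangle_{B_{r_k}(x_k)}>M_k/2$. Testing the equation with a cutoff bounds this average by $Cr_k^{-n-2}\|u_k\|_{L^1}$, so $r_k\to0$.

For $k\ge4$, apply Lemma 3.3 with $K=M_k/4$ and $A=4$. Part (b) says that $f_k(u_k)\le M_k/2$ in $B_{\theta\rho_k}(x_k)$, which forces $r_k>\theta\rho_k$. Hence $\rho_k<\frac14$ for large $k$, and
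$$d_k=\tfrac14M_k\rho_k^2\le CM_kr_k^2.\tag{3.5}$$

**Step 2: Blow-up.** Define
$$v_k=\frac{u_k(x_k+r_k\,\cdot)-u_k(x_k)}{M_kr_k^2},\qquad g_k(s)=\frac{f_k(u_k(x_k)+M_kr_k^2s)}{M_k}.$$
Then $v_k(0)=0$, $g_k(0)\to0$, and $\langle g_k(v_k)\rangle_{B_1}>\frac12$. For $R\le1/(4r_k)$, the definition of $M_k$, Lemma 3.3(a), and (3.5) give
$$\langle g_k(v_k)\rangle_{B_R}\le1,\qquad\langle(v_k)_+\rangle_{B_R}\le C .$$
Lemma 3.2, applied to $v_k(R\,\cdot)$, yields $\langle|v_k|\rangle_{B_R}\le CR^2$ for $1\le R\le1/(4r_k)$. By (F2), a subsequence converges to some $(v,g)\in\mathcal{WS}(\mathbb R^n)$ with the same growth bound.

**Step 3: Contradiction.** For a test function $\zeta\ge\chi_{B_1}$,
$$-\int v\,\Delta\zeta=\lim_k\int g_k(v_k)\,\zeta\ge\tfrac12|B_1|,$$
so $v$ is not harmonic. In particular it is not constant.

Since $\langle v\rangle_{B_R}\le0$ for all $R$, there is a point $x_0$ with $v(x_0)<\min\{0,\sup v\}$. At this point,
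$$g(v(x_0))=\lim_kg_k(v(x_0))\le\lim_kg_k(0)=0 .$$
This contradicts Proposition 3.4 and proves (2.1).

**Step 4: The derivative bounds.** By (2.1), Lemma 3.3 applies with $K=f(u(x))+\|u\|_{L^1}$ and $A=A(n)$. Part (c) gives (2.2). It also gives (2.3), because $\rho\le\frac14$ and $F(u(x))\ge d/(2K)\ge\rho^2/2$. ∎

## 4. The rate of singularities and the size of the singular set

We assume (2.4) throughout this section. Then $f(T_f)=+\infty$ in all cases. Otherwise $f$ would be bounded and convex on $\mathbb R$, hence constant, and $u$ would be smooth. In particular, $\Sigma(u)$ has measure zero.

### 4.1. Proofs of Theorem 2.2 and Corollary 2.3

*Proof of Theorem 2.2.* **Step 1: Removing the lower order term.** Let $E\ne\emptyset$. Fix $R$ with $B_R(E)\Subset\Omega$, and put $L=R^{-n-2}\|u\|_{L^1(B_R(E))}$. By (F1), there is $r_0\le R/8$ such that $f(u)>L$ in $U=B_{2r_0}(E)$.

Apply Theorem 2.1, rescaled to the balls $B_R(x_0)$ with $x_0\in E$. In $U\setminus\Sigma(u)$ we obtain
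$$|D^2u|+\sqrt{f'(u)}\,|\nabla u|\le Cf(u),\qquad|\nabla u|\le Cf(u)\min\big\{R,\sqrt{F(u)}\big\},\tag{4.1}$$
$$\langle f(u)\rangle_{B_r(x)}\le Cf(u(x))\qquad\text{for }r\le R/4.\tag{4.2}$$

**Step 2: $F$ is finite.** Take a regular point $x\in B_{2r_0}(x_0)$, and follow the segment from $x$ to $x_0$ up to its first singular point. Along it, $y\mapsto\int_{u(x)}^{u(y)}ds/f$ is $CR$-Lipschitz by (4.1), while $u(y)\to T_f$. Hence $F(u(x))<+\infty$.

**Step 3: The $C^{1,1}$ bound.** The function $w=F(u)$ is continuous in $U$ and vanishes exactly on $\Sigma(u)$. Away from $\Sigma(u)$ it is locally $C^{1,1}$, and
$$\nabla w=-\frac{\nabla u}{f(u)},\qquad D^2w=-\frac{D^2u}{f(u)}+\frac{f'(u)\,\nabla u\otimes\nabla u}{f(u)^2}\quad\text{a.e.}$$
By (4.1) and the equation,
$$|D^2w|\le C,\qquad|\nabla w|^2\le Cw,\qquad\Delta w\ge1\qquad\text{a.e. in }U\setminus\Sigma(u).$$
So $\sqrt w$ is $C$-Lipschitz in $B_{2r_0}(x_0)$, which gives the upper bound in (2.5). It also shows that $w$ is differentiable at each singular point $z$ of this ball, with $\nabla w(z)=0$ and $|\nabla w(x)|\le C|x-z|$.

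Now take $x,y\in B_{2r_0}(x_0)$. If the segment $[x,y]$ meets $\Sigma(u)$, the last inequality gives $|\nabla w(x)-\nabla w(y)|\le C|x-y|$. If it does not, the Hessian bound gives the same conclusion.

**Step 4: Nondegeneracy.** We argue as in the obstacle problem [4]. Let $x_1$ be a regular point close to $x_0$. The function $w-|x-x_1|^2/(2n)$ is subharmonic in $B_r(x_1)\setminus\Sigma(u)$, positive at $x_1$, and negative on $\Sigma(u)$. It is therefore positive somewhere on $\partial B_r(x_1)$. Letting $x_1\to x_0$ completes the proof of (2.5).

**Step 5: Proof of (2.6).** Let $t_r=\min_{\overline B_r(x_0)}u$, so that $F(t_r)=\max_{\overline B_r(x_0)}w$. By (2.5),
$$\tfrac1C\,\kappa(t_r)\le r^2f'(t_r)\le2n\,\kappa(t_r).\tag{4.3}$$
Stability bounds $r^2f'(t_r)$ by the first Dirichlet eigenvalue of $B_1$. Moreover $t_r<T_f$ depends continuously on $r$ and tends to $T_f$ as $r\downarrow0$. Hence, for some $t_*<T_f$,
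$$\kappa\le C\qquad\text{on }[t_*,T_f).\tag{4.4}$$

With $\ell=\log(1/F)$, we have the identity
$$(\log f)'=\kappa\,\ell'\qquad\text{a.e.}\tag{4.5}$$
Integrating it and using (4.4) gives
$$f(t)/f(s)\le\big(F(s)/F(t)\big)^C\qquad\text{for }t_*\le s<t<T_f.\tag{4.6}$$
After decreasing $r_0$, (2.5) and (4.6) show that $f(t_r)$ is comparable to $f(F^{-1}(r^2))$.

Finally, let $x\in\overline B_r(x_0)$ satisfy $u(x)=t_r$. Applying (4.2) in $B_{2r}(x)$ gives $\langle f(u)\rangle_{B_r(x_0)}\le Cf(t_r)$. ∎

The next lemma selects the favorable levels.

**Lemma 4.1.** *Let $m\in\{1,2\}$ and suppose that $\int^{T_f}f^{m-1}=+\infty$. For every $\sigma\in(0,1/m)$ there are levels $t_j\uparrow T_f$ with*
$$\log f(t_j)\ge\sigma\ell(t_j)\qquad\text{and}\qquad\kappa(t_j)\ge\sigma .$$

*Proof.* Let $\varphi=\log f-\sigma\ell$. If $\varphi$ were bounded above near $T_f$, then
$$f^{m-1}=-f^mF'\le-C'F^{-m\sigma}F'$$
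would be integrable there, contrary to the assumption.

So the locally Lipschitz function $\varphi$ is unbounded above. Hence there are points arbitrarily close to $T_f$ at which $\varphi>0$ and $\varphi'>0$. By (4.5), $\varphi'=(\kappa-\sigma)\ell'$, and $\ell'>0$. ∎

*Proof of Corollary 2.3.* We have $\min_{\overline B_r(x_0)}f'(u)=f'(t_r)$, and $t_r$ takes every value near $T_f$. The claims follow from (4.3), (4.4), and Lemma 4.1 with $m=1$. ∎

### 4.2. Proofs of Theorem 2.4 and Corollary 2.5

We use the following estimate of Figalli and Franceschini. Let $f$ be $C^2$ near $T_f$, with $f(T_f)=+\infty$, and assume:

- **(H1)** If $T_f=+\infty$, then $f'(t)\ge(\log t)^{2+\gamma}$ for some $\gamma>0$ and all large $t$.
- **(H2)** There is a continuous increasing function $\omega$ with $\omega(0)=0$ such that $f'(s)/f'(t)\le\omega(f(s)/f(t))$ for all $s<t$ near $T_f$.

Then every $(u,f)\in\mathcal{WS}(\Omega)$ satisfies, for $\mu\in[\frac12,1)$ and $t_*$ close to $T_f$,
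$$f'(u)\,f(u)^2\,e^{2\mu J(u)}\,\chi_{\{u>t_*\}}\in L^1_{\rm loc}(\Omega).\tag{4.7}$$
For solutions without singular points this is the a priori bound [6, Proposition 4.3]. It passes to all solutions by [6, Proposition 4.6] and Fatou's lemma, as in the proof of [6, Theorem 2.18].

**Lemma 4.2.** *Under (2.4), both (H1) and (H2) hold.*

*Proof.* For $t_*\le s<t<T_f$, monotonicity of $f'$ gives
$$F(s)\ge\frac1{f'(t)}\int_s^t\frac{f'}{f}=\frac{\log(f(t)/f(s))}{f'(t)} .$$
Combining this with (4.4) and $f'(s)\le f'(t)$, we get
$$\frac{f'(s)}{f'(t)}\le\frac{C+1}{1+\log(f(t)/f(s))},$$
which gives (H2).

Now let $T_f=+\infty$. By (4.6), $-F'=1/f\ge F^p/C'$ for some $p>1$. Hence $F(t)\le C't^{-1/(p-1)}$ for large $t$. Since $F(t)\ge t/f(2t)$, we find $f(2t)\ge t^{p/(p-1)}/C'$. By convexity, $f'$ grows at least like a positive power of $t$, and (H1) follows. ∎

*Proof of Theorem 2.4.* For $t$ close to $T_f$, define $r$ by $Cr^2=F(t)$, where $C$ is the constant in (2.5). Then $u\ge t$ in all of $B_r(E)$.

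The function $f'f^2e^{2\mu J}$ is nondecreasing, and $f,f'\ge1$ near $T_f$. By Lemma 4.2 we may use (4.7), and Chebyshev's inequality gives
$$|B_r(E)|\le\frac{C'}{f'(t)f(t)^2e^{2\mu J(t)}}\le C'F(t)^{\mu Q(t)}=C'\,(Cr^2)^{\mu Q(t)} .$$
As $t\uparrow T_f$, the radius $r$ runs through all small values. The upper and lower Minkowski dimensions are the $\limsup$ and the $\liminf$ of $n-\log|B_r(E)|/\log r$. Taking these limits and then letting $\mu\uparrow1$ proves the theorem. ∎

*Proof of Corollary 2.5.* Since $\Sigma(u)$ is a countable union of compact sets, it suffices to bound $\limsup Q$ from below. Along the levels of Lemma 4.1,
$$\log f\ge\sigma\ell,\qquad\log f'\ge\ell+\log\sigma.\tag{4.8}$$
We also use the identities $J'=\sqrt\tau\,(\log f)'$ and $(\log f')'=\tau\,(\log f)'$.

(i) Take $m=1$ and $\sigma<1$, and suppose first that $b<+\infty$. With $\alpha=\sigma a$ and $\beta=b/\sigma$, we have $\alpha\le\sqrt\tau\le\beta$ for large $t$. Hence $(\alpha+\beta)\sqrt\tau\ge\tau+\alpha\beta$. Integrating,
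$$J\ge\frac{\log f'+\alpha\beta\log f}{\alpha+\beta}-C' .$$
Inserting (4.8) and letting $\sigma\uparrow1$, we obtain
$$\limsup Q\ge3+2\,\frac{1+ab}{a+b}=5-2\,\frac{(1-a)(b-1)}{a+b}.$$
If $b=+\infty$, we use $J\ge\alpha\log f-C'$ instead, which gives $\limsup Q\ge3+2a$.

(ii) Take $m=2$. We have $J\ge\alpha\log f-C'$ whenever $\alpha=0$ or $0<\alpha<\sqrt{\gamma_-}$. By (4.8), $\limsup Q\ge1+2\sigma(1+\alpha)$. Now let $\sigma\uparrow\frac12$ and $\alpha\to\sqrt{\gamma_-}$. ∎

## 5. The two-dimensional case

The idea is to differentiate the equation. In the plane, stability makes the mass of $f'(u)$ in small balls tend to zero, and this replaces a Dini condition.

*Proof of Theorem 1.4.* Normalize $\|u\|_{L^1(B_1)}=1$ and put $V=f'(u)$. By [6, Theorem 1.7] and a covering argument,
$$|\nabla u|+|D^2u|\le C_0\qquad\text{a.e. in }B_{7/8},$$
with $C_0$ universal. Testing stability with a logarithmic cutoff gives
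$$\int_{B_r(x)}V\le\frac C{\log(1/r)}\qquad\text{for }x\in B_{3/4},\ r\le\tfrac18.\tag{5.1}$$

Approximate $f$ by Lipschitz functions with derivative $\min\{f',k\}$. Since $u$ is Lipschitz and $V\in L^1_{\rm loc}$, we may pass to the limit in the chain rule. Thus, in $B_{7/8}$,
$$-\Delta\,\partial_iu=V\,\partial_iu\qquad\text{in distributions.}\tag{5.2}$$

**Step 1: A Riesz potential bound.** We claim that, for $x\in B_{3/4}$ and $r\le\frac18$,
$$I(x,r):=\int_{B_r(x)}\frac{V(y)\,|\nabla u(y)|}{|x-y|}\,dy\le\frac C{\log(1/r)}.\tag{5.3}$$
Let $p=|\nabla u(x)|$ and $\rho=p/(100C_0)\le1/100$. For $|y-x|\ge\rho$ we have $|\nabla u(y)|\le C|x-y|$, so (5.1) controls this part of the integral.

For the remaining part we may assume $p>0$. Let $e=\nabla u(x)/p$. By Taylor's formula,
$$\sup_{B_\rho(x)}u\le u(x)+p\rho+C_0\rho^2\le u(x)+3p\rho-25C_0\rho^2\le\inf_{B_\rho(x+4\rho e)}u .$$
Since $f'$ is nondecreasing, (5.1) gives
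$$\sup_{B_\rho(x)}V\le\langle V\rangle_{B_\rho(x+4\rho e)}\le\frac C{\rho^2\log(1/\rho)} .$$
Also $|\nabla u|\le C\rho$ in $B_\rho(x)$. So the region $|y-x|<\rho$ contributes at most
$$\frac{C\min\{r,\rho\}}{\rho\log(1/\rho)}\le\frac C{\log(1/r)} .$$
When $r<\rho$, the last inequality uses that $s\log(1/s)$ increases on $(0,1/e)$. This proves (5.3).

**Step 2: The modulus of continuity.** Let $N$ be the Newtonian potential of $V\partial_iu\,\chi_{B_{3/4}}$. By (5.2), $\partial_iu-N$ is harmonic in $B_{3/4}$, with universally bounded $L^1$ norm. It therefore suffices to estimate $\nabla N$, whose defining integral converges absolutely and is bounded, by (5.3).

Let $x,x'\in B_{1/2}$ with $r=|x-x'|\le1/64$. The ball $B_{2r}(x)$ contributes at most $C\big(I(x,2r)+I(x',3r)\big)$ to $|\nabla N(x)-\nabla N(x')|$. Outside this ball, the two kernels differ by at most $Cr|x-y|^{-2}$. Splitting the exterior region at $|x-y|=\sqrt r$, we obtain
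$$|\nabla N(x)-\nabla N(x')|\le C\big(I(x,2r)+I(x',3r)+I(x,\sqrt r)+\sqrt r\big)\le\frac C{\log(1/r)} .$$
Pairs at distance greater than $1/64$ are covered by the bound $C_0$. Rescaling the estimate to interior balls gives $u\in C^2(B_1)$.

**Step 3: Optimality.** Consider the stable radial solution of [6, Remark 2.27]. There $f(t)=1-a/\log\frac1{1-t}$ near $t=1$, with $a>0$ small, and $1-u\simeq|x|^2$. Hence $|\Delta u(x)-\Delta u(0)|\simeq1/\log(1/|x|)$. ∎
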